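\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\def\bC{\mathbb{C}}
\def\bZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{The Genus of Curves on a Very General Abelian Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a curve of $c$ times the minimal class on a very general principally polarized abelian variety of dimension $n$ has genus at most $cn+(c-1)^2$, as conjectured by Debarre in 1994. The bound holds for the arithmetic genus of every one-dimensional subscheme, and it is strict when $n$ and $c$ are both at least 3. The proof is by specialization to a product with an elliptic curve. It also gives a vanishing theorem for line bundles on such curves, and extends to arbitrary polarizations and to very general Jacobians.
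\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following analogue of Castelnuovo's problem for projective curves.

\begin{question}\label{main_question}
Let $(A,\theta)$ be a very general principally polarized complex abelian variety of dimension $n\ge2$. How large can the genus of a curve of given degree on $A$ be?
\end{question}

The class of a curve on $A$ is a positive integer multiple $c\gamma$ of the \textbf{minimal class} $\gamma=\theta^{n-1}/(n-1)!$, and its degree is then $cn$. Debarre \cite[\S 5]{debarre} showed that a smooth curve of class $c\gamma$ on any principally polarized abelian variety has genus less than $(2cn-1)^2/(2n-2)$. He conjectured that on a generic one, the genus is at most $cn+(c-1)^2$.

We prove this conjecture, with no hypothesis on the singularities of the curve.

\begin{thm}\label{main_thm}
Let $(A,\theta)$ be a very general principally polarized abelian variety of dimension $n\ge2$, and let $Z\subset A$ be a one-dimensional closed subscheme of class $c\gamma$. Then, the arithmetic genus $p_a(Z)=1-\chi(\cO_Z)$ satisfies
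\begin{equation*}
p_a(Z)\le cn+(c-1)^2.
\end{equation*}
Moreover, $H^1(Z,L|_Z)=0$ for every line bundle $L$ on $A$ with $c_1(L)=t\theta$ and $t>c$.
\end{thm}

For $n=2$, the inequality is the adjunction formula, and for $n=3$, it follows from the sharper results of Macr\`{i}-Schmidt \cite{ms}, which use stability conditions. Curves with $c=1$ are described by Matsusaka's criterion, and those with $c=2$ by Welters \cite{welters}. When $n$ is fixed and $c$ is sufficiently large, the inequality for integral curves can be extracted from the Halphen-type bounds of \cite{ccd}. For arbitrary $n$ and $c$, Pareschi-Popa \cite[\S 6]{pp} improved Debarre's bound to one of size $nc^2/2$, and Alvarado \cite{alvarado} has recently compared genus and degree by means of Seshadri constants. As far as we know, the conjecture was open in every dimension $n\ge4$. We do not address which values of $c$ occur; for this, see \cite{egs,es}.

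Equality holds in Theorem \ref{main_thm} for all divisors when $n=2$, for the Abel-Jacobi curve when $(n,c)=(3,1)$, and for Abel-Prym curves, which have genus $2n+1$, when $c=2$ and $n\le5$. On the other hand, we have:

\begin{thm}\label{strict_thm}
If $n\ge3$ and $c\ge3$, then the inequality of Theorem \ref{main_thm} is strict.
\end{thm}

Theorem \ref{main_thm} is the principal case of a statement about all polarizations. If $\lambda$ is a polarization of type $(d_1,\ldots,d_n)$ on $A$, where $d_1|\cdots|d_n$, we put
\begin{equation*}
\gamma_A=\frac{\lambda^{n-1}}{(n-1)!\,d_1\cdots d_{n-1}}\qquad\text{and}\qquad m_i=\frac{d_n}{d_i}.
\end{equation*}

\begin{thm}\label{polarized_thm}
Let $(A,\lambda)$ be a very general polarized abelian variety of type $(d_1,\ldots,d_n)$, where $n\ge2$. Then, every one-dimensional closed subscheme $Z\subset A$ has class $c\gamma_A$ for some integer $c\ge1$, and
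\begin{equation}\label{genus_bound}
-\chi(\cO_Z)\le m_1c^2+(m_2+\cdots+m_{n-1})c.
\end{equation}
Moreover, for every integer $t$ with $td_1>c$ and every line bundle $L$ on $A$ with $c_1(L)=t\lambda$, we have
\begin{equation}\label{vanishing}
H^1(Z,L|_Z)=0.
\end{equation}
\end{thm}

The argument applies to smaller families as well.

\begin{thm}\label{jacobian_thm}
The conclusions of Theorem \ref{main_thm} hold for the Jacobian of a very general curve $D$ of genus $n\ge2$, and for that of a very general hyperelliptic curve $D$ of genus $n\ge2$.
\end{thm}

Here, the genus bound is attained in every dimension for $c=1$ and $c=2$. For $c=1$, take $D$ itself. For $c=2$, take the union of $D$ and $p+q-D$, where $p,q\in D$ are general; the two components meet at $p$ and at $q$.

The proofs are by induction on $n$. After some preliminaries in \S \ref{prelim}, we study in \S \ref{product} a curve $Z$ on a product $B\times E$, where $E$ is an elliptic curve. Filtering functions on $E$ by pole order, we replace $Z$ by a collection of $k$ curves on $B$, and show that this lowers $-\chi$ by at most $k$ times the degree of $Z$ over $E$. The construction is a version, for an elliptic fiber, of Green's partial elimination ideals \cite{green}. In \S \ref{main_pf}, we specialize $A$ to $B\times E$ with $B$ very general, and obtain Theorems \ref{main_thm}, \ref{polarized_thm}, and \ref{jacobian_thm}. The strategy of specializing to a non-simple abelian variety and projecting to a factor was used by Pirola \cite{pirola} and Voisin \cite{voisin} to bound gonality from below. Theorem \ref{strict_thm} is proven in \S \ref{strict_pf}.

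\section{Preliminaries}\label{prelim}

\subsection{Conventions}

The base field is $\bC$. A \textit{curve} on a projective variety is a closed subscheme of dimension 1; it may be reducible or non-reduced, and may have embedded or isolated points. If $Y$ is a subscheme of dimension at most 1, then $[Y]$ denotes its associated 1-cycle, which is zero when $Y$ is finite. The empty scheme is regarded as finite. We identify homology and cohomology by Poincar\'{e} duality, and a polarization with its class in $H^2(A,\bZ)$.

A statement holds for a \textit{very general} point of an irreducible variety if it holds outside a countable union of proper closed subsets. We write $\cA_d$ for the coarse moduli space of polarized abelian varieties of type $d=(d_1,\ldots,d_n)$, which is irreducible.

\subsection{Curve classes}

Let $(A,\lambda)$ have type $d$. For a suitable basis $x_1,y_1,\ldots,x_n,y_n$ of $H^1(A,\bZ)$, we have $\lambda=\sum d_i\,x_iy_i$, and therefore
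\begin{equation}\label{gamma_formula}
\gamma_A=\sum_{i=1}^n m_i\prod_{j\neq i}x_jy_j.
\end{equation}
As $m_n=1$, the class $\gamma_A$ is integral and indivisible.

\begin{lem}\label{classes}
If $A$ has Picard number 1, then every curve on $A$ has class $c\gamma_A$ for some integer $c\ge1$.
\end{lem}

\begin{proof}
By Hard Lefschetz, the rational Hodge classes of degree $2n-2$ form a line, which is spanned by $\gamma_A$. The coefficient $c$ is an integer because $\gamma_A$ is indivisible, and is positive because $\lambda$ is ample.
\end{proof}

We will use Mattuck's theorem \cite[\S 17.4]{bl}: on a very general member of $\cA_d$, every rational Hodge class of degree $2p$ is a multiple of $\lambda^p$. In particular, the Picard number is 1. Note also that an abelian variety of Picard number 1 is simple.

\subsection{Specialization}\label{specialization}

\begin{defn}
A polarized abelian variety $(A,\lambda)$ of dimension $n\ge2$ is \textbf{good} if \eqref{genus_bound} and \eqref{vanishing} hold for all $c\ge1$, all curves $Z\subset A$ of class $c\gamma_A$, and all $L$ as in Theorem \ref{polarized_thm}.
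\end{defn}

Nothing is required of curves whose class is not proportional to $\gamma_A$.

Let $W\subset\cA_d$ be an irreducible closed subvariety. Adding a level structure, we obtain a finite surjection $T\to W$ from an irreducible variety carrying a polarized abelian scheme $\cX\to T$. The classes $\gamma_{\cX_s}$ form a locally constant section of the relative cohomology, and the class of a subscheme is locally constant in a flat family. Hence, the curves $Z$ on fibers of $\cX$ with class $c\gamma_{\cX_s}$ and $\chi(\cO_Z)=\chi$ are parametrized by an open and closed subscheme $H_{c,\chi}$ of the relative Hilbert scheme. They all have the same Hilbert polynomial, so $H_{c,\chi}$ is projective over $T$.

\begin{lem}\label{spread}
Let $A_0$ be any member of $W$, and let $A$ be a very general member.
\begin{enumerate}[(a)]
\item If $A$ contains a curve $C$ of class $c\gamma_A$, then $A_0$ contains a curve $Z$ of class $c\gamma_{A_0}$ with $\chi(\cO_Z)=\chi(\cO_C)$, lying in the same irreducible component of $H_{c,\chi}$ as $C$.
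\item If $A_0$ is good, then so is $A$.
\end{enumerate}
\end{lem}

\begin{proof}
The schemes $H_{c,\chi}$ have countably many irreducible components in total, and each has closed image in $T$. Discarding the images which are proper subsets of $T$ proves (a), and hence the part of (b) concerning \eqref{genus_bound}.

Let $P_t\to T$ be the part of the relative Picard scheme parametrizing line bundles of class $t\lambda$. It is a torsor under the dual abelian scheme, so is proper over $T$, and it carries a universal line bundle because $\cX\to T$ has a section. By semicontinuity, the pairs $(Z,L)$ with $H^1(Z,L|_Z)\neq0$ form a closed subset of $H_{c,\chi}\times_TP_t$. Its image in $T$ is closed, and, if $td_1>c$, does not contain the points corresponding to $A_0$. We discard these countably many images as well.
\end{proof}

\subsection{Abelian surfaces}

\begin{lem}\label{surfaces}
Every polarized abelian surface is good.
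\end{lem}

\begin{proof}
Here, $\gamma_A=\lambda/d_1$ and $\gamma_A^2=2m_1$. Let $Z$ have class $c\gamma_A$, and let $Z'\subset Z$ be the effective divisor with the same cycle. The kernel of $\cO_Z\to\cO_{Z'}$ has finite length, so
\begin{equation*}
-\chi(\cO_Z)\le-\chi(\cO_{Z'})=\tfrac12(Z')^2=m_1c^2,
\end{equation*}
and $H^1(Z,L|_Z)=H^1(Z',L|_{Z'})$. If $td_1>c$, then $L$ and $L(-Z')$ are both ample, so have no higher cohomology. Thus, $H^1(Z',L|_{Z'})=0$.
\end{proof}

\section{Curves on a product with an elliptic curve}\label{product}

Throughout this section, $B$ is a projective variety, $E$ is a smooth curve of genus 1, and $Z\subset B\times E$ is a curve. Let $\pi:B\times E\to B$ be the projection.

Choose a point $o\in E$ such that $B\times\{o\}$ contains no associated point of $Z$, and write $\cO(1)$ for the line bundle $\cO(B\times\{o\})$. The degree $e$ of $\cO(1)$ on $Z$ will be called the \textit{degree of $Z$ over $E$}.

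\subsection{The subschemes $Y_j$}

Let $V_N=H^0(E,\cO_E(No))$, and let $R=\bigcup_NV_N$ be the coordinate ring of $E-\{o\}$. Let $\Sigma=\{0,2,3,4,\ldots\}$. For each $j\in\Sigma$, fix $f_j\in R$ with a pole of order exactly $j$ at $o$, taking $f_0=1$. For $N\ge1$, the $N$ functions $f_j$ with $j\le N$ form a basis of $V_N$.

Let $\cJ\subset\cO_B\otimes R$ be the ideal of $Z\cap(B\times(E-\{o\}))$, and let $\cQ_N$ be the image of $\cO_B\otimes V_N$ in $(\cO_B\otimes R)/\cJ$. We get a chain of coherent sheaves on $B$,
\begin{equation*}
0=\cQ_{-1}\subset\cQ_0=\cQ_1\subset\cQ_2\subset\cQ_3\subset\cdots.
\end{equation*}
For $j\in\Sigma$, the quotient $\cQ_j/\cQ_{j-1}$ is generated by the global section $f_j$, so
\begin{equation*}
\cQ_j/\cQ_{j-1}\cong\cO_{Y_j}
\end{equation*}
for a closed subscheme $Y_j\subset B$. Explicitly, a local function $a$ on $B$ vanishes on $Y_j$ if and only if, locally, $\cJ$ contains an element $af_j+\sum_{i<j}a_if_i$.

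\begin{lem}\label{Yj}
The subschemes $Y_j$ have the following properties.
\begin{enumerate}[(a)]
\item $Y_l\subset Y_j$ whenever $l\ge j+2$.
\item $Z\subset Y_0\times E$.
\item For $N\gg0$, we have $\chi(\cQ_N)=\chi(\cO_Z)+Ne$, and $Y_N$ is finite of length $e$.
\item Each $Y_j$ has dimension at most 1, and $\sum_j[Y_j]=\pi_{*}[Z]$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), multiply an element $af_j+\sum_{i<j}a_if_i$ of $\cJ$ by $f_{l-j}$.

By the choice of $o$, a section of a line bundle vanishes on $Z$ as soon as it vanishes on $Z\cap(B\times(E-\{o\}))$. Applied to functions pulled back from $B$, this gives (b). It also shows that $\cQ_N$ is the image of the restriction map
\begin{equation*}
\cO_B\otimes V_N=\pi_{*}\cO(N)\to\pi_{*}\cO_Z(N).
\end{equation*}
As $\cO(1)$ is $\pi$-ample, the higher direct images of $\cI_Z(N)$ and $\cO_Z(N)$ vanish for $N\gg0$. For such $N$, we therefore have $\cQ_N=\pi_{*}\cO_Z(N)$, and if $H$ is an ample line bundle on $B$, then Riemann-Roch on $Z$ gives
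\begin{equation*}
\chi(\cQ_N\otimes H^{m})=\chi(\cO_Z(N)\otimes\pi^{*}H^{m})=\chi(\cO_Z)+Ne+m\deg(\pi^{*}H|_Z).
\end{equation*}
Subtracting the same formula for $N-1$, we find that the Hilbert polynomial of $Y_N$ is the constant $e$. This proves (c).

Finally, $\pi|_Z$ is finite over the complement of a finite subset of $B$. Thus, the sheaf $\pi_{*}\cO_Z(N)$ has support of dimension at most 1, and its associated 1-cycle is $\pi_{*}[Z]$. For $N\gg0$, it is filtered by the $\cO_{Y_j}$ with $j\le N$, and (d) follows.
\end{proof}

\subsection{The Euler characteristic}

\begin{prop}\label{chi_estimate}
Let $Z_1,\ldots,Z_k$ be those terms of the sequence $(Y_j)_{j\in\Sigma}$ that have dimension 1. Then, $\sum_i[Z_i]=\pi_{*}[Z]$, and
\begin{equation*}
-\chi(\cO_Z)\le ke-\sum_{i=1}^k\chi(\cO_{Z_i}).
\end{equation*}
\end{prop}

\begin{proof}
The first claim is Lemma \ref{Yj}(d). By parts (a) and (c) of the same lemma, every $Y_j$ contains a subscheme of length $e$. In particular, $\chi(\cO_{Y_j})\ge e$ whenever $Y_j$ is finite. For $N\gg0$, exactly $N-k$ of the $Y_j$ with $j\le N$ are finite, so
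\begin{equation*}
\chi(\cO_Z)+Ne=\chi(\cQ_N)=\sum_{j\in\Sigma,\ j\le N}\chi(\cO_{Y_j})\ge\sum_{i=1}^k\chi(\cO_{Z_i})+(N-k)e.\qedhere
\end{equation*}
\end{proof}

\subsection{Vanishing of $H^1$}

\begin{prop}\label{h1_estimate}
Let $P$ and $M$ be line bundles on $B$ and $E$, respectively. Suppose that:
\begin{enumerate}[(i)]
\item $\deg M$ is positive and greater than every coefficient of $\pi_{*}[Z]$, and
\item $H^1(Y,P|_Y)=0$ for every curve $Y\subset B$ for which $\pi_{*}[Z]-[Y]$ is effective or zero.
\end{enumerate}
Then, $H^1(Z,(P\boxtimes M)|_Z)=0$.
\end{prop}

\begin{proof}
We denote the pullback of $M$ to $B\times E$ again by $M$, and put $\cF=\pi_{*}(M|_Z)$. The fibers of $\pi$ have dimension 1, so $R^1\pi_{*}(M|_Z)$ is a quotient of $R^1\pi_{*}M=0$. It is therefore enough to show that $H^1(B,\cF\otimes P)=0$.

Let $\cG\subset\cF$ be the image of $\cO_B\otimes H^0(E,M)$. We claim that $\cF/\cG$ has finite support. Let $y$ be the generic point of a one-dimensional component of $\pi(Z)$, with residue field $K$. The map $\pi|_Z$ is finite over a neighborhood of $y$, and its fiber $Z_y$ is an effective divisor on $E_K$. The degree of $Z_y$ is at most the length of $(\pi_{*}\cO_Z)_y$, which is a coefficient of $\pi_{*}[Z]$. By (i), we have $H^1(E_K,M(-Z_y))=0$, so
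\begin{equation*}
K\otimes H^0(E,M)\to H^0(Z_y,M|_{Z_y})=\cF\otimes K
\end{equation*}
is surjective. Nakayama's lemma gives $\cG_y=\cF_y$, proving the claim.

It remains to see that $H^1(B,\cG\otimes P)=0$. A complete flag in $H^0(E,M)$ induces a filtration of $\cG$ whose graded pieces are structure sheaves of closed subschemes of $B$. These have dimension at most 1, and their cycles add up to $\pi_{*}[Z]$. We conclude by (ii).
\end{proof}

\section{The genus bound}\label{main_pf}

The results of the previous section supply the inductive step.

\begin{prop}\label{step}
Let $n\ge3$ and $d_1|\cdots|d_n$. Let $(B,\mu)$ be a good polarized abelian variety of type $(d_2,\ldots,d_n)$ and Picard number 1, and let $E$ be an elliptic curve with its polarization of degree $d_1$. Then, $A_0=B\times E$, with the product polarization $\lambda$, is good.
\end{prop}

\begin{proof}
The polarization $\lambda$ has type $(d_1,\ldots,d_n)$, and by \eqref{gamma_formula},
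\begin{equation*}
\gamma_{A_0}=\gamma_B\times[\mathrm{pt}]+m_1\,[\mathrm{pt}]\times[E].
\end{equation*}
Let $Z\subset A_0$ be a curve of class $c\gamma_{A_0}$. Then, $\pi_{*}[Z]$ has class $c\gamma_B$, and $Z$ has degree $e=m_1c$ over $E$.

Let $Z_1,\ldots,Z_k\subset B$ be as in Proposition \ref{chi_estimate}. By Lemma \ref{classes}, $Z_i$ has class $c_i\gamma_B$, where the $c_i$ are positive integers with sum $c$. Because $B$ is good, we have
\begin{equation}\label{on_B}
-\chi(\cO_{Z_i})\le m_2c_i^2+(m_3+\cdots+m_{n-1})c_i.
\end{equation}
As $1\le c_i\le c$, we also have
\begin{equation}\label{numerical}
\sum_{i=1}^kc_i(c_i-1)\le\sum_{i=1}^kc(c_i-1)=c(c-k).
\end{equation}
Using Proposition \ref{chi_estimate}, these two inequalities, and $m_2\le m_1$, we get
\begin{align*}
-\chi(\cO_Z)&\le km_1c+m_2\sum_{i=1}^kc_i(c_i-1)+(m_2+\cdots+m_{n-1})c\\
&\le km_1c+m_1c(c-k)+(m_2+\cdots+m_{n-1})c\\
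&=m_1c^2+(m_2+\cdots+m_{n-1})c,
\end{align*}
which is \eqref{genus_bound}.

Now, let $L$ have class $t\lambda$, where $td_1>c$. Then, $L\cong P\boxtimes M$, where $c_1(P)=t\mu$ and $\deg M=td_1$. By Lemma \ref{classes}, the coefficients of $\pi_{*}[Z]$ are at most $c$, so condition (i) of Proposition \ref{h1_estimate} holds. A curve $Y$ as in condition (ii) has class $c'\gamma_B$ with $c'\le c<td_2$, so $H^1(Y,P|_Y)=0$ because $B$ is good. We obtain \eqref{vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{polarized_thm}]
By Mattuck's theorem and Lemma \ref{classes}, we need only show that a very general member of $\cA_d$ is good. For $n=2$, this is Lemma \ref{surfaces}. For $n\ge3$, there is by induction a good $(B,\mu)$ of type $(d_2,\ldots,d_n)$ and Picard number 1. Proposition \ref{step} produces one good member of $\cA_d$, and Lemma \ref{spread}(b) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}]
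Take all $d_i$ equal to 1 in Theorem \ref{polarized_thm}, and note that $1+c^2+(n-2)c=cn+(c-1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jacobian_thm}]
Let $W_n$ be the closure, in the moduli space of principally polarized abelian varieties, of the locus of Jacobians of smooth (respectively, smooth hyperelliptic) curves of genus $n$. It is irreducible, and its very general member has endomorphism ring $\bZ$ by \cite{mori}, hence Picard number 1.

We show by induction that a very general member of $W_n$ is good, the case $n=2$ being Lemma \ref{surfaces}. Let $D'$ be a very general (respectively, very general hyperelliptic) curve of genus $n-1$. Attaching an elliptic curve $E$ to $D'$ (at a Weierstrass point, in the hyperelliptic case) shows that $J(D')\times E$ lies in $W_n$. This product is good by Proposition \ref{step}, and we conclude by Lemmas \ref{spread}(b) and \ref{classes}.
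\end{proof}

\begin{rem}
Some genericity is needed, both in Theorem \ref{main_thm} and for the factor $B$ in Proposition \ref{step}. Let $A$ be a product of $r\ge2$ principally polarized abelian surfaces $(B_i,\theta_i)$. Choose smooth curves $C_i\subset B_i$ of class $c\theta_i$ through the origin, where $c\ge2$, and let $Z$ be their union in $A$. Then, $Z$ has class $c\gamma$ and $p_a(Z)=r(c^2+1)$, which exceeds $cn+(c-1)^2$ by $(r-1)(c-1)^2$. Specializing further, one finds curves with the same invariants on a product of $n$ elliptic curves. This is the reason that we split off only one elliptic curve at a time.
\end{rem}

We do not determine the exact maximum in Question \ref{main_question}. For fixed $n$, the quadratic order of growth in $c$ is correct, as one sees from hypersurface sections of a fixed surface in $A$. On the Jacobian of a non-hyperelliptic curve $D$, one can take this surface to be $\operatorname{Sym}^2D$. A smooth curve on it of class $k\theta$ has $c=k(n-1)$, and its genus is the right-hand side below.

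\begin{question}
Let $(A,\theta)$ be a principally polarized abelian variety of dimension $n\ge2$ and Picard number 1. Does every curve $Z\subset A$ of class $c\gamma$ satisfy
\begin{equation*}
p_a(Z)\le1+\frac{cn(c+2n-4)}{2(n-1)}\,?
\end{equation*}
\end{question}

The answer is yes for $n=2$ by Lemma \ref{surfaces}, and for $n=3$ by Theorem \ref{ms_bound} below.

\section{Proof of Theorem \ref{strict_thm}}\label{strict_pf}

In this section, all polarizations are principal. We call a curve $Z$ of class $c\gamma$ on an abelian variety of dimension $n$ \textit{extremal} if $-\chi(\cO_Z)=c^2+(n-2)c$. We first classify the extremal curves on $B\times E$, and then show that they do not deform to a very general abelian variety.

\subsection{Extremal curves on $B\times E$}

The induction starts from the following result. It is the bound of Macr\`{i}-Schmidt on $\ch_3$ of a tilt-semistable object of rank one, applied to an ideal sheaf.

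\begin{thm}[{\cite[\S 3]{ms}}]\label{ms_bound}
Let $(A,\theta)$ be a principally polarized abelian threefold of Picard number 1, and let $Z\subset A$ be a curve of degree $\delta=\theta\cdot[Z]$. Then, $-\chi(\cO_Z)\le\delta^2/12+\delta/2$.
\end{thm}

With $\delta=3c$, the bound is $\frac34c(c+2)$, which is less than $c^2+c$ for $c\ge3$. Thus, Theorem \ref{strict_thm} holds for $n=3$.

\begin{lem}\label{extremal}
Let $n\ge4$, and assume Theorem \ref{strict_thm} in dimension $n-1$. Let $B$ be very general of dimension $n-1$, and let $Z\subset B\times E$ be an extremal curve with $c\ge3$. Then, $n=4$, and $Z$ is an effective divisor on $S=D\times E$, where $D\subset B$ is an Abel-Jacobi curve. Moreover, $\cO_S(Z)\cong M_1\boxtimes M_2$, where $\deg M_1=\deg M_2=c$.
\end{lem}

\begin{proof}
Equality must hold in \eqref{on_B} for each $i$, and in \eqref{numerical}. Thus, each $Z_i$ is extremal, and each $c_i$ is either 1 or $c$. The second possibility is excluded by assumption.

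By Lemma \ref{Yj}(b), $Y_0$ has dimension 1, so is one of the $Z_i$. Hence, $[Y_0]=[D]$ for an integral curve $D$ of minimal class, which generates $B$ because $B$ is simple. By the Matsusaka-Ran criterion \cite[\S 11.8]{bl}, $D$ is smooth and $B$ is its Jacobian. A very general principally polarized abelian variety of dimension at least 4 is not a Jacobian, so $n=4$ and $D$ has genus 3. As $Y_0$ is extremal, $\chi(\cO_{Y_0})=-2=\chi(\cO_D)$, so $Y_0=D$ and $Z\subset S$.

Let $Z'\subset Z$ be the effective divisor on $S$ with the same cycle as $Z$. We have $\Hom(B,E)=0$, so $\Pic(S)=\Pic(D)\times\Pic(E)$. Because $Z'$ has degree $c$ over each factor, $\cO_S(Z')\cong M_1\boxtimes M_2$ with $\deg M_1=\deg M_2=c$. Then,
\begin{equation*}
\chi(\cO_{Z'})=\chi(\cO_S)-\chi(M_1^{-1})\chi(M_2^{-1})=-c(c+2)=\chi(\cO_Z),
\end{equation*}
and so $Z=Z'$.
\end{proof}

\subsection{Deformations of the surface $D\times E$}

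\begin{lem}\label{lift}
Let $Z\subset S\subset B\times E$ be as in Lemma \ref{extremal}. Let $\cX$ be a projective abelian scheme over $\bC[[s]]$ with special fiber $B\times E$, and let $\cZ\subset\cX$ be a flat closed subscheme with special fiber $Z$. Then, there is a flat closed subscheme $\cS\subset\cX$ with special fiber $S$.
\end{lem}

\begin{proof}
The normal bundle $N_D$ of $D$ in $B$ is globally generated, of rank 2 and degree 4. It has no trivial quotient, because $H^0(B,\Omega_B)\to H^0(D,\omega_D)$ is injective. A non-zero map $M_1\to N_D$ would yield a globally generated quotient line bundle of degree at most $4-c\le1$, which would have to be trivial. Hence, $H^0(D,N_D\otimes M_1^{-1})=0$. The normal bundle $N_S$ of $S$ in $B\times E$ is the pullback of $N_D$, and $H^0(E,M_2^{-1})=0$, so the K\"{u}nneth formula gives
\begin{equation}\label{no_obstruction}
H^1(S,N_S(-Z))=0.
\end{equation}

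Let a subscript $m$ denote reduction modulo $s^{m+1}$. We construct compatible flat subschemes $\cS_m\subset\cX_m$ containing $\cZ_m$, starting from $\cS_0=S$. Suppose that $\cS_m$ is given. Locally, it is cut out by two functions lifting a regular sequence of equations for $S$. These lie in the ideal of $\cZ_m$, and lifting them to the ideal of $\cZ_{m+1}$ gives, locally, a flat extension of $\cS_m$ containing $\cZ_{m+1}$.

The local flat extensions of $\cS_m$ form a torsor under $N_S$. As $\cZ$ is flat, a function $s^{m+1}h$ vanishes on $\cZ_{m+1}$ if and only if the reduction of $h$ vanishes on $Z$. Therefore, the extensions containing $\cZ_{m+1}$ form a torsor under $N_S(-Z)$, which has a global section by \eqref{no_obstruction}. This defines $\cS_{m+1}$. Grothendieck's existence theorem now provides $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{strict_thm}]
We have already seen the case $n=3$. Let $n=4$, and suppose that a very general $A$ contains an extremal curve $C$ with $c\ge3$. Let $B$ be a very general principally polarized abelian threefold. By Lemma \ref{spread}(a), there is an extremal curve $Z\subset B\times E$ in the same irreducible component of $H_{c,\chi}$ as $C$. Choose a smooth connected curve $U$, not necessarily complete, with a map to this component whose image contains both points. Let $\cX_U\to U$ be the resulting abelian scheme.

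Apply Lemmas \ref{extremal} and \ref{lift} over the completed local ring of $U$ at a point corresponding to $Z$. We find that $S=D\times E$ lies on an irreducible component of the relative Hilbert scheme of $\cX_U\to U$ that dominates $U$. This component is proper over $U$, so it also contains a two-dimensional subscheme of $A$. By Mattuck's theorem, the class of the latter is a positive multiple of $\theta^2$. The same is then true of the class of $S$ in $B\times E$. However, if $\mu$ is the polarization of $B$, then $\pi^{*}\mu^2\cdot[S]=0$ because $\pi(S)$ is a curve, whereas $\pi^{*}\mu^2\cdot\theta^2=12$. This contradiction settles the case $n=4$.

For $n\ge5$, we argue by induction. By Lemma \ref{extremal}, there are no extremal curves with $c\ge3$ on $B\times E$ when $B$ is very general. By Lemma \ref{spread}(a), there are none on a very general $A$.
\end{proof}

\begin{thebibliography}{99}

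\bibitem{alvarado}
N.~Alvarado, \emph{Seshadri constants and the degree of curves in abelian varieties}, arXiv:2606.09418.

\bibitem{bl}
C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Grundlehren Math. Wiss. 302, Springer, 2004.

\bibitem{ccd}
L.~Chiantini, C.~Ciliberto, and V.~Di Gennaro, \emph{The genus of projective curves}, Duke Math. J. \textbf{70} (1993), 229--245.

\bibitem{debarre}
O.~Debarre, \emph{Degrees of curves in abelian varieties}, Bull. Soc. Math. France \textbf{122} (1994), 343--361; arXiv:alg-geom/9210005.

\bibitem{egs}
P.~Engel, O.~de Gaay Fortman, and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem{es}
P.~Engel and S.~Schreieder, \emph{On the degree of subvarieties on abelian varieties}, arXiv:2606.31894.

\bibitem{green}
M.~Green, \emph{Generic initial ideals}, in: Six lectures on commutative algebra, Progr. Math. 166, Birkh\"{a}user, 1998, 119--186.

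\bibitem{ms}
E.~Macr\`{i} and B.~Schmidt, \emph{Derived categories and the genus of space curves}, Algebr. Geom. \textbf{7} (2020), 153--191.

\bibitem{mori}
S.~Mori, \emph{The endomorphism rings of some abelian varieties}, Japan. J. Math. \textbf{2} (1976), 109--130.

\bibitem{pp}
G.~Pareschi and M.~Popa, \emph{Castelnuovo theory and the geometric Schottky problem}, J. Reine Angew. Math. \textbf{615} (2008), 25--44.

\bibitem{pirola}
G.~P.~Pirola, \emph{Curves on generic Kummer varieties}, Duke Math. J. \textbf{59} (1989), 701--708.

\bibitem{voisin}
C.~Voisin, \emph{Chow rings and gonality of general abelian varieties}, Ann. H. Lebesgue \textbf{1} (2018), 313--332.

\bibitem{welters}
G.~E.~Welters, \emph{Curves of twice the minimal class on principally polarized abelian varieties}, Indag. Math. \textbf{49} (1987), 87--109.

\end{thebibliography}

\end{document}
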